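# The branching overlap gap property obstructs all stable algorithms: sharp low-degree hardness for spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Subag's Hessian descent and its successors optimize a mixed $p$-spin Hamiltonian up to an explicit value $\mathsf{ALG}$, which is conjectured to be the limit of efficient computation. We prove that polynomials of degree $o(N)$ exceed $\mathsf{ALG}+\varepsilon$ with probability $o(1)$. This holds for every finite mixture, on the sphere and on the cube, with or without an external field. It also holds for sparse random Max-CSPs of large density. The main step is a general theorem: the branching overlap gap property implies strong low-degree hardness. This answers a question of Huang and Sellke.

## 1. Introduction

### 1.1 Models

Configurations are unit vectors and energies are of order one. We write $|\cdot|$ for the Euclidean norm.

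**Spin glasses.** Let $\xi(s)=\sum_{p=1}^{\bar p}\gamma_p^2s^p$ be a nonlinear polynomial. Let $h\ge0$ and $\mathbf h=h(1,\dots,1)/\sqrt N$. An instance $x=(x^{(p)})_p$ consists of tensors with i.i.d. standard Gaussian entries, and
$$H(x,\sigma)=H^\circ(x,\sigma)+\langle\mathbf h,\sigma\rangle,\qquad H^\circ(x,\sigma)=N^{-1/2}\sum_p\gamma_p\langle x^{(p)},\sigma^{\otimes p}\rangle .$$
Thus $H^\circ$ has covariance $\xi(\langle\sigma,\sigma'\rangle)/N$. We maximize over $\Sigma$, which is either the unit sphere or the cube $\{\pm N^{-1/2}\}^N$.

On the sphere, $\mathsf{ALG}=\sqrt{h^2+\xi'(1)}$ if $h^2+\xi'(1)\ge\xi''(1)$. Otherwise
$$\mathsf{ALG}=\hat q\sqrt{\xi''(\hat q)}+\int_{\hat q}^1\sqrt{\xi''(s)}\,ds,$$
where $\hat q\in[0,1)$ solves $h^2+\xi'(\hat q)=\hat q\,\xi''(\hat q)$. For $h=\gamma_1=0$ this is Subag's value $\int_0^1\sqrt{\xi''}$.

On the cube, with $Z$ a standard Gaussian,
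$$\mathsf{ALG}=\inf_\nu\Big\{\mathbb E\,\Phi_\nu\big(0,h+\sqrt{\xi'(0)}Z\big)-\frac12\int_0^1s\,\xi''(s)\nu(s)\,ds\Big\}.\tag{1}$$
Here $\nu$ ranges over nonnegative step functions, not necessarily monotone, and $\Phi_\nu$ is the Cole–Hopf solution of
$$\partial_s\Phi+\tfrac12\xi''\big(\partial_{zz}\Phi+\nu(\partial_z\Phi)^2\big)=0,\qquad \Phi(1,z)=|z|.$$
By $L^1$ continuity in $\xi''\nu$, this is the extended Parisi formula of [AMS].

**Random Max-CSPs.** Let $f$ be a $\{0,1\}$-valued predicate of a fixed number of $\pm1$ inputs, with mean $\bar f$. Assume that $\xi(s)=\sum_{S\ne\emptyset}\hat f(S)^2s^{|S|}$ is nonlinear. An instance $x$ consists of $M=\lceil\alpha N\rceil$ i.i.d. constraints. Each applies $f$ to i.i.d. uniform variables with i.i.d. uniform signs. Identify assignments with points of the cube and put
$$H(x,\sigma)=(NM)^{-1/2}\sum_{i\le M}\big(f_{x_i}(\sigma)-\bar f\big).$$
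The satisfied fraction is $\bar f+H\sqrt{N/M}$. Define $\mathsf{ALG}$ by (1) with $h=0$.

### 1.2 Previous results

On the sphere, $\mathsf{ALG}$ is reached in polynomial time [Sub1, HS4]. On the cube, with $\gamma_1=0$, it is reached whenever the extended Parisi formula has a minimizer [Mon, AMS, Sel1]. Under the same conditions, local algorithms reach it for Max-CSPs as $\alpha\to\infty$ [CHM].

There are three kinds of known lower bounds.

* **Sharp, for Lipschitz algorithms.** Huang and Sellke introduced the branching overlap gap property (OGP). They showed that *overlap-concentrated* algorithms, such as Lipschitz ones, cannot exceed $\mathsf{ALG}$ for even mixtures [HS1], and proved Lipschitz hardness for all spherical mixtures [HS2]. The method has been extended to even Max-CSPs [JMSS], perceptrons [HSS] and random polynomial equations [MS]. Low-degree polynomials need not be overlap-concentrated.
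* **Not sharp, for low-degree polynomials.** For pure models with even $p\ge4$, polynomials of degree $o(N)$ cannot get within some small constant of the true maximum [GJW, HS3].
* **Sharp, for constant degree in one family.** Sellke [Sel2] proved that polynomials of degree $O(1)$ cannot exceed $\mathsf{ALG}$ in the pure spherical model.

Huang and Sellke write in [HS3]: "It would be extremely interesting to deduce strong low degree hardness from the branching OGP." We do this.

### 1.3 New results

An *algorithm* $A$ is any measurable map from an instance and an independent random seed to $\Sigma$. Let $x'$ be a $\tau$-perturbation of $x$. For spin glasses this means $x'=e^{-\tau}x+\sqrt{1-e^{-2\tau}}\,g$, with $g$ an independent copy of $x$. For CSPs it means that each constraint is resampled with probability $1-e^{-\tau}$. The same seed is used on $x$ and $x'$.

**Theorem 1.** *Fix $\varepsilon>0$ and one of the models above. For a CSP assume $\alpha\ge\alpha_0(f,\varepsilon)$. There are $c,C>0$ such that for all $N$, all $0<\tau\le c$ and every algorithm $A$,*
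$$\mathbb P\Big(H(x,A(x))\ge\mathsf{ALG}+\varepsilon\ \text{ and }\ |A(x)-A(x')|\le c\Big)\le Ce^{-cN\tau}.$$

The constants do not depend on $A$. So any rule that selects points above $\mathsf{ALG}+\varepsilon$ must jump a macroscopic distance once $\tau\gg1/N$.

**Corollary 2.** *In the setting of Theorem 1, say that $A$ succeeds if $H(x,A(x))\ge\mathsf{ALG}+\varepsilon$.*

**(a) Stable algorithms.** *If $\mathbb E|A(x)-A(x')|^2\to0$ for some $\tau_N\to0$ with $N\tau_N\to\infty$, then the success probability tends to $0$.*

**(b) Degree $o(N)$.** *Let $F$ be an $\mathbb R^N$-valued polynomial of degree at most $D$, possibly with random coefficients, with $\mathbb E|F|^2\le B$. For CSPs, this means a sum of functions of at most $D$ constraints each. On the sphere, output $F/|F|$ and count $|F|<1$ as failure. On the cube, output $\operatorname{sign}(\sqrt NF_i-U_i)/\sqrt N$ with $U_i$ i.i.d. uniform on $[-1,1]$. If $B,D\ge1$ and $BD\le N/2$, then*
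$$\mathbb P(\text{success})\le C\,\frac{BD}{N}\log\frac N{BD}.$$

**(c) No normalization.** *For spin glasses, let $F$ be any nonzero polynomial map of degree $o(\sqrt N)$. Then $F/|F|$ on the sphere, or $\operatorname{sign}(F)/\sqrt N$ on the cube, succeeds with probability $o(1)$.*

**(d) Circuits.** *For CSPs, let $N$ be a power of two and write the constraints in binary. Unbounded fan-in AND/OR/NOT circuits of fixed depth $\Delta\ge2$ and size $\exp(o(N^{1/(\Delta-1)}))$ succeed with probability $o(1)$.*

Part (b) is sharp in both energy and degree. The message-passing algorithms that reach $\mathsf{ALG}-\varepsilon$ in spin glasses are Lipschitz, so constant-degree polynomials approximate them [HS1, Sel2]. Polynomials of degree $C(\varepsilon)N$ come within $\varepsilon$ of the true maximum [HS3]. Under the usual heuristic that degree $D$ corresponds to time $e^{\tilde O(D)}$, part (b) predicts that beating $\mathsf{ALG}$ takes essentially exponential time. We do not claim a lower bound for general polynomial-time algorithms.

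Theorem 1 follows from a model-independent result, Theorem 3, and a computation of the branching OGP threshold, Theorem 4.

## 2. The general theorem

### 2.1 Setting

For each $N$ we have an instance law $\mu$, a reversible semigroup $P_t$ and a pseudometric $\rho$, of one of two types.

* **Gaussian.** The law $\mu$ is standard Gaussian on $\mathbb R^M$, and $P_t(x,\cdot)$ is the law of $e^{-t}x+\sqrt{1-e^{-2t}}g$ with $g\sim\mu$. We take $\rho(x,y)=\|x-y\|$ for a seminorm with $\|x\|\le|x|/\sqrt N$ and $\mathbb E\|g\|\le1$. Call $x$ *typical* if $\|x\|\le2$.
* **Resampling.** The law $\mu$ is the product of $M\ge N$ copies of an atomless law, and $P_t$ resamples each coordinate with probability $1-e^{-t}$. We take $\rho$ to be Hamming distance divided by $M$. Every $x$ is typical. Atoms can always be removed by attaching an unused uniform label to each coordinate.

Let $\Sigma$ be a compact subset of the unit ball of $\mathbb R^N$. Let $H(x,\sigma)$ be measurable in $x$ and continuous in $\sigma$. Assume that, for some $L$ independent of $N$,
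$$|H(x,\sigma)-H(y,\sigma)|\le L\rho(x,y),\qquad \Big|\int H(x,\sigma)\,\mu(dx)\Big|\le L.\tag{2}$$
All spaces are standard Borel, and maximizers over compact sets are chosen measurably.

CSPs with $\alpha\ge1$ satisfy (2). For spin glasses, let $\operatorname{Lip}(x)$ be the Lipschitz constant of $H^\circ(x,\cdot)$ on the unit ball. The standard net bound for Gaussian tensors gives $C_0=C_0(\xi)$ with $\mathbb E\operatorname{Lip}(g)\le C_0$ and $\operatorname{Lip}(x)\le C_0|x|/\sqrt N$. Then (2) holds with $\|x\|=\operatorname{Lip}(x)/C_0$.

### 2.2 The branching OGP threshold

A *schedule* of depth $d=d(\mathbf s)\ge0$ is a list $\mathbf s=((t_1,a_1),\dots,(t_d,a_d))$ of nonnegative *times* $t_j$ and *steps* $a_j$. Attach instances $x_u$ to the vertices of the $k$-ary tree of depth $d$. The root instance has law $\mu$. The children of a vertex $u$ of depth $j-1$ receive independent samples from $P_{t_j}(x_u,\cdot)$.

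An *ultrametric tree rooted at* $m\in\mathbb R^N$ is a family of points $(m_u)$ whose root is $m$ and whose edge increments satisfy the following. They have length $a_j$ at depth $j$, they are mutually orthogonal, and they are orthogonal to $m$. Put
$$H_\lambda(x,m)=\max_{\sigma\in\Sigma}\big[H(x,\sigma)-\lambda|m-\sigma|\big],$$
$$\operatorname{Val}_N(\mathbf s,k,\lambda)=\sup_m\ \mathbb E\max_{(m_u)}\ k^{-d}\sum_{u\text{ leaf}}H_\lambda(x_u,m_u),$$
where the maximum is over ultrametric trees rooted at $m$. Finally, let
$$\mathsf{BOGP}=\inf_{\lambda,\delta>0}\ \sup_{\mathbf s:\ \text{all }a_j\le\delta}\ \inf_k\ \limsup_{N\to\infty}\operatorname{Val}_N(\mathbf s,k,\lambda).$$
Above this level, densely branching ultrametric trees of solutions do not exist. This is the obstruction of [HS1, HS2], written with a distance penalty in place of an overlap tolerance.

### 2.3 Statements

A *$\tau$-pair* is an exchangeable pair of random states $(\omega,\omega')$, with instances $x=x(\omega)$ and $x'=x(\omega')$, such that $x\sim\mu$ and the law of $x'$ given $\omega$ is $P_\tau(x,\cdot)$. An *output* is a function of the state with values in $\mathbb R^N$. Primes denote evaluation at $\omega'$. An algorithm gives a $\tau$-pair whose state consists of the instance and the shared seed.

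**Theorem 3.** *Assume (2). For every $\varepsilon>0$ there are $c,C>0$ such that for all $N$, all $0<\tau\le c$ and every $\tau$-pair with output $\sigma\in\Sigma$,*
$$\mathbb P\big(H(x,\sigma)\ge\mathsf{BOGP}+\varepsilon,\ |\sigma-\sigma'|\le c\big)\le Ce^{-cN\tau}.$$

**Theorem 4.** *For the spin glasses of §1.1, $\mathsf{BOGP}\le\mathsf{ALG}$. For the CSPs, $\limsup_{\alpha\to\infty}\mathsf{BOGP}\le\mathsf{ALG}$.*

Versions of Theorem 4 are known for even or spherical models [HS1, HS2, JMSS]. We give a short direct proof, which also covers odd interactions on the cube and predicates such as those of Max-3-SAT and Max-3-XOR.

**Idea of the proof of Theorem 3.** Earlier proofs build a tree from the outputs of the algorithm, and overlap concentration is needed to control its shape. We instead define a potential $W(x,m)$: the value of the best tree rooted at $(x,m)$, minus $\beta|m|^2$.

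Many separated good points in a small ball contain a nearly regular simplex. The center of that simplex has strictly larger potential. So near a local maximum of $W$, the good points are covered by a bounded number of smaller balls (Lemma 7). We use this in two ways.

1. An output that is not a local maximum can be improved while staying stable, at the cost of a constant factor in probability (Lemma 9). This can happen only a bounded number of times.
2. A stable output that is a local maximum has a bounded number of possible moves under each $\tau$-perturbation. After $O(1/\tau)$ perturbations the instance is nearly fresh, yet the output is near a list of size $e^{O(1/\tau)}$ known in advance. Such a list almost never contains a good point (Lemma 8).

Lemma 8 borrows the correlation inequality of [HS3] and the idea of enumerating moves from [Sel2]. Ramsey's theorem was introduced to OGP arguments in [GK].

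### 2.4 Standard facts

Let $F$ be $1$-Lipschitz for $\rho$.

* **(F1)** $P_tF$ is $1$-Lipschitz.
* **(F2)** If $y\sim P_t(x,\cdot)$, then each one-sided deviation of $F(y)$ from its mean by $u$ has probability at most $e^{-Nu^2/2}$.
* **(F3)** If $x$ is typical, then $|P_tF(x)-P_{t'}F(x)|\le4\sqrt{|t-t'|}$ and $|P_tF(x)-\int F\,d\mu|\le3e^{-t}$.
* **(F4)** An instance $x\sim\mu$ is atypical with probability at most $e^{-N/2}$. If also $x'\sim P_\tau(x,\cdot)$ with $\tau\le1/2$, then $\mathbb P(\rho(x,x')>\sqrt{2\tau}+u)\le e^{-Nu^2/2}$.

Facts (F1) and (F3) follow by coupling the noise. Facts (F2) and (F4) follow from Gaussian concentration or McDiarmid's inequality. Facts (F1)–(F3) also hold for a function of $k$ independent samples from $P_t(x,\cdot)$ that is $1$-Lipschitz for $k^{-1}\sum_i\rho(y_i,y_i')$.

* **(F5)** Given $t\ge0$, the states of a $\tau$-pair can be enlarged to form a $\tau$-pair with new instances $z,z'$, such that the law of $z$ given $\omega$ is $P_t(x,\cdot)$.

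In the Gaussian case, adjoin an independent pair $(g,g')$ of standard Gaussian vectors with correlation $e^{-\tau}$, and put $z=e^{-t}x+\sqrt{1-e^{-2t}}g$. In the resampling case, give each coordinate an independent seed consisting of a Bernoulli$(1-e^{-t})$ bit and a fresh value. Let $z_i$ be the fresh value if the bit is $1$, and $x_i$ otherwise. The second state uses the same seed where $x_i'=x_i$ and an independent seed elsewhere. In both cases the enlarged pair is exchangeable, and the law of $z'$ given the enlarged first state is $P_\tau(z,\cdot)$.

## 3. Proof of Theorem 3

By rescaling, assume $L=1$. We may assume $\varepsilon\le1$ and, by enlarging $C$, that $N$ is large. No constant below depends on $N$, on $\tau$ or on the pair.

### 3.1 Constants and the potential

Let $\beta=\varepsilon/8$ and $E_*=\mathsf{BOGP}+\varepsilon$. Choose $\lambda$ and $\delta$ so that every schedule with steps at most $\delta$ satisfies
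$$\inf_k\limsup_N\operatorname{Val}_N(\mathbf s,k,\lambda)<E_*-7\beta.\tag{3}$$
Decrease $\delta$ so that $\delta\le1$ and $\lambda\delta\le\beta$. Choose $T\ge1$ with $3e^{-T}\le\beta$. Put
$$\Lambda=\lambda+4,\qquad r_*=\frac\delta{16},\qquad\eta=\frac{\beta r_*^2}{24},\qquad J=\lfloor4\beta/\eta\rfloor+1,$$
$$r_J=r_*,\qquad r_j=\frac{\beta\,(r_{j+1}/5)^2}{32\Lambda}\quad(0\le j<J),\qquad\zeta=\frac{\beta r_0^2}{32\Lambda}.$$
We assume throughout that $\sqrt{2\tau}\le r_0/2$.

Let $\mathcal T$ be the set of multiples of $\zeta^2$ in $[0,T+1]$. Let $\mathcal S$ be the finite set of schedules of depth at most $2\beta/\zeta+1$ whose times lie in $\mathcal T$ and whose steps are multiples of $\zeta/2$ in $[0,\delta]$.

For an integer $k$, define functions indexed by schedules. For the empty schedule, $V_\emptyset=\min(H_\lambda-E_*,0)$. If $(t,a)\mathbf s$ is obtained by prepending $(t,a)$ to $\mathbf s$, then
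$$V_{(t,a)\mathbf s}(x,m)=\mathbb E\max_{v_1,\dots,v_k}\frac1k\sum_{i=1}^kV_{\mathbf s}(y_i,m+v_i).$$
Here the $y_i\sim P_t(x,\cdot)$ are independent, and the maximum is over orthogonal vectors of length $a$. By induction, each $V_{\mathbf s}$ is nonpositive, $1$-Lipschitz in $x$ and $\lambda$-Lipschitz in $m$.

**Lemma 5.** *If $k$ is a large enough constant, then for large $N$ we have $\int V_{\mathbf s}(x,m)\,\mu(dx)\le-6\beta$ for all $\mathbf s\in\mathcal S$ and all $m$.*

*Proof.* Since $\mathcal S$ is finite, we may fix $\mathbf s$. By (3), choose $k'$ with $\operatorname{Val}_N(\mathbf s,k',\lambda)\le E_*-7\beta$ for large $N$. Unrolling the recursion, the integral is the expected leaf average of $V_\emptyset(x_u,m_u)$ over a random $k$-ary tree of points. This tree is rooted at $m$, and its sibling increments are orthogonal.

At each vertex, independently keep a uniformly random ordered set of $k'$ children. The expected leaf average is unchanged, and the remaining instances have the $k'$-ary law.

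Consider the unit directions of $m$ and of the remaining increments, omitting zero vectors. Any two of them satisfy $\mathbb E\langle e,e'\rangle^2\le1/k$. Indeed, siblings are orthogonal. In any other case, suppose $e$ is at least as deep as $e'$. Condition on the full tree and on the choices that determine $e'$ and the parent of $e$. Then $e$ is uniform among $k$ orthonormal vectors, and Bessel's inequality applies.

The number of directions is bounded in terms of $k'$ and $d(\mathbf s)$. So Gram–Schmidt, started from $m$, gives an ultrametric tree rooted at $m$ whose leaves have moved by $o_k(1)$ in probability, uniformly in $N$ and $m$. They always move by at most $2\delta d(\mathbf s)$. Hence the integral is at most $-7\beta+o_k(1)$. ∎

Fix such a $k$ with $k\ge\zeta^{-2}$, and define
$$V(x,m)=\max_{\mathbf s\in\mathcal S}\big[V_{\mathbf s}(x,m)-\zeta d(\mathbf s)\big],\qquad W(x,m)=V(x,m)-\beta\min(|m|,2)^2.$$
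Then $W\le V\le0$ and
$$|W(x,m)-W(y,\tilde m)|\le\rho(x,y)+\Lambda|m-\tilde m|.\tag{4}$$
If $W(x,m)\ge-2\beta$, then $|m|\le\sqrt2$ and any maximizing schedule has depth at most $2\beta/\zeta$.

### 3.2 Few good points near a local maximum

**Lemma 6.** *There is a constant $n_0$ with the following property. Let $r\ge r_0$, and let $m_1,\dots,m_{n_0}$ lie in a ball of radius $\delta/2$ with pairwise distances at least $r$. Then there are:*

* *nonempty index sets $I_0,I$ with $\max I_0<\min I$ and $|I|=k$;*
* *a multiple $a$ of $\zeta/2$ in $[r/2,\delta]$;*
* *orthogonal vectors $(v_i)_{i\in I}$ of length $a$;*

*such that $|m_i-\bar m-v_i|\le\zeta$ for $i\in I$, where $\bar m$ is the average of $(m_j)_{j\in I_0}$.*

*Proof.* Color each pair by its squared distance, to precision $\vartheta$. For large $n_0$, Ramsey's theorem gives $k_0+k$ points whose squared distances are all within $\vartheta$ of $2a_0^2$, for some $a_0\in[r/\sqrt2,\delta/\sqrt2]$. Let $I_0$ index the first $k_0$ of them and $I$ the rest. Expressing inner products through squared distances gives, for $i,i'\in I$,
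$$\langle m_i-\bar m,m_{i'}-\bar m\rangle=a_0^2\big(1_{i=i'}+1/k_0\big)+O(\vartheta).$$
If $\vartheta$ and $1/k_0$ are small enough constants, Gram–Schmidt moves these $k$ vectors by at most $\zeta/2$ to orthogonal vectors of length $a_0$. Round $a_0$ down to a multiple of $\zeta/2$. ∎

**Lemma 7.** *There are constants $n$ and $c_1>0$ such that the following holds for large $N$. Let $x$ be typical, $t\in[0,T+1]$, $r\in[r_0,\delta]$ and $\ell\ge-2\beta$. Let $B$ be a closed ball of radius at most $\delta/2$ with*
$$\max_{m\in B}W(x,m)\le\ell+\beta r^2/8.\tag{5}$$
*Then there is a set $Z$ of at most $n$ points such that, with probability at least $1-e^{-c_1N}$ over $y\sim P_t(x,\cdot)$, every $m\in B$ with $W(y,m)\ge\ell$ is within distance $r$ of $Z$.*

*Proof.* Put $n=n_0|\mathcal S|$ and $c_1=\zeta^2/(4n)$. Suppose that no $Z$ works.

Draw $y_1,\dots,y_n$ independently from $P_t(x,\cdot)$. Successively try to choose $m_i\in B$ with $W(y_i,m_i)\ge\ell$, at distance more than $r$ from $m_1,\dots,m_{i-1}$. Here $m_i$ is a function of $y_1,\dots,y_i$. By assumption, all $n$ choices succeed with probability at least $e^{-c_1nN}=e^{-N\zeta^2/4}$.

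When they do, $n_0$ of the indices share a maximizing schedule $\mathbf s$ in $V(y_i,m_i)$, and $d(\mathbf s)\le2\beta/\zeta$. Apply Lemma 6 to these indices. The number of possible tuples $(\mathbf s,I_0,I,a)$ is a constant $C_1$. Fix one that occurs with probability at least $e^{-N\zeta^2/4}/C_1$.

On this event, $\bar m\in B$ and $|\bar m|,|m_i|\le\sqrt2$. Orthogonality gives $|k^{-1}\sum_iv_i|=a/\sqrt k\le\zeta$. Therefore
$$\frac1k\sum_{i\in I}|m_i|^2\ge\frac1k\sum_{i\in I}|\bar m+v_i|^2-4\zeta\ge|\bar m|^2+a^2-7\zeta.$$
We also have $V_{\mathbf s}(y_i,m_i)\ge\ell+\zeta d(\mathbf s)+\beta|m_i|^2$ for $i\in I$. It follows that
$$\max_{(v_i)}\frac1k\sum_{i\in I}V_{\mathbf s}(y_i,\bar m+v_i)\ \ge\ \ell+\zeta d(\mathbf s)+\beta\big(|\bar m|^2+a^2\big)-(\lambda+7)\zeta.\tag{6}$$

The point $\bar m$ depends only on the $y_j$ with $j<\min I$, which are independent of $(y_i)_{i\in I}$. Conditioning on them gives a *deterministic* $\bar m\in B$, with $|\bar m|\le\sqrt2$, for which (6) holds with probability at least $e^{-N\zeta^2/4}/C_1$. For large $N$ this exceeds $e^{-N\zeta^2/2}$.

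By (F2), the mean of the left side of (6) is therefore at least the right side minus $\zeta$. That mean is $V_{(t,a)\mathbf s}(x,\bar m)$. By (F3), rounding $t$ down to $\mathcal T$ costs at most $4\zeta$. The resulting schedule lies in $\mathcal S$ and has depth $d(\mathbf s)+1$. Hence
$$W(x,\bar m)\ge\ell+\beta a^2-(\lambda+13)\zeta>\ell+\beta r^2/4-4\Lambda\zeta\ge\ell+\beta r^2/8.$$
This contradicts (5). ∎

### 3.3 Local maxima are unstable

Put
$$\overline W(x,m)=\max_{|v|\le\delta/4}W(x,m+v).$$
This function also satisfies (4). Call $(x,m)$ *$\ell$-stuck* if
$$\mathbb E_{z\sim P_t(x,\cdot)}\overline W(z,m)\le\ell+\eta\qquad\text{for all }t\in\mathcal T.$$
For a $\tau$-pair with output $m$, define the event
$$\mathcal G(\ell,r)=\{W(x,m)\ge\ell,\ \ W(x',m')\ge\ell,\ \ |m-m'|\le r\}.$$

**Lemma 8.** *For every $\ell\ge-2\beta$ and every $\tau$-pair with an output,*
$$\mathbb P\big(\mathcal G(\ell,r_*),\ \text{and both $(x,m)$ and $(x',m')$ are $\ell$-stuck}\big)\le Ce^{-cN\tau}.$$

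*Proof.* Call this symmetric event $\mathcal E$, and let $p$ be its probability. Let $K$ be the least even integer with $K\tau\ge T$, so that $K\tau\le T+1$. Let $\omega_0,\dots,\omega_K$ be the stationary reversible Markov chain whose consecutive pairs have the law of $(\omega,\omega')$. Write $x_i$ and $m_i$ for its instances and outputs. Let $\mathcal E_K$ be the event that all consecutive pairs lie in $\mathcal E$.

*Lower bound.* The operator $\mathsf Q\varphi(\omega)=\mathbb E[1_{\mathcal E}\,\varphi(\omega')\mid\omega]$ is a self-adjoint contraction on $L^2$. Since $K$ is even, Jensen's inequality for its spectral measure gives
$$\mathbb P(\mathcal E_K)=\langle1,\mathsf Q^K1\rangle\ge\langle1,\mathsf Q1\rangle^K=p^K.\tag{7}$$

*Looking backward.* By induction, the law of $x_i$ given $\omega_0$ is $P_{i\tau}(x_0,\cdot)$. By reversibility, the law of $x_0$ given $\omega_i$ is $P_{i\tau}(x_i,\cdot)$. If $x_i$ is typical and $(x_i,m_i)$ is $\ell$-stuck, then (F3) and $4\zeta\le\eta$ give
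$$\mathbb E[\overline W(x_0,m_i)\mid\omega_i]\le\ell+2\eta.$$
Let $\mathcal E_K'$ be the part of $\mathcal E_K$ on which all $x_i$ are typical and
$$\overline W(x_0,m_i)\le\ell+3\eta=\ell+\beta r_*^2/8\qquad\text{for all }i.\tag{8}$$
By (F2) and (F4),
$$\mathbb P(\mathcal E_K\setminus\mathcal E'_K)\le(K+1)\big(e^{-N/2}+e^{-N\eta^2/2}\big).$$

*Looking forward.* Condition on $\omega_0$, with $x_0$ typical. We build deterministic sets $Z_i$ with $|Z_i|\le n^i$, starting from $Z_0=\{m_0\}$. Call $w\in Z_{i-1}$ *low* if $W(x_0,\cdot)\le\ell+\beta r_*^2/8$ on the ball $B(w,\delta/8)$. For each low $w$, apply Lemma 7 to this ball with $x=x_0$, $t=i\tau$ and $r=r_*$. Let $Z_i$ be the union of the resulting sets. Outside an event of probability $Kn^Ke^{-c_1N}$, all these applications hold for $y=x_i$.

Suppose that they hold and that $\mathcal E'_K$ occurs. We claim that $m_i$ is within $r_*$ of $Z_i$ for every $i$. Assume that $m_{i-1}$ is within $r_*$ of $w\in Z_{i-1}$. Then $|m_i-w|\le2r_*=\delta/8$, so
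$$m_i\in B(w,\delta/8)\subset B(m_i,\delta/4).$$
By (8), $w$ is low. Since $W(x_i,m_i)\ge\ell$, the point $m_i$ is within $r_*$ of $Z_i$. This proves the claim.

Consequently some $w\in Z_K$ has $V(x_K,w)\ge\ell-\lambda r_*\ge-3\beta$. On the other hand, Lemma 5 and (F3) give $\mathbb E[V_{\mathbf s}(x_K,w)\mid\omega_0]\le-5\beta$ for each $w\in Z_K$ and $\mathbf s\in\mathcal S$. By (F2), such a $w$ exists with probability at most $n^K|\mathcal S|e^{-2N\beta^2}$.

Adding these bounds gives $\mathbb P(\mathcal E_K)\le C^Ke^{-cN}$. By (7), $p\le Ce^{-cN/K}\le Ce^{-cN\tau/(T+1)}$. ∎

### 3.4 Other outputs can be improved

For $0\le j\le J$, let $\ell_j=-2\beta+j\eta/2$. Let $\pi_j$ be the supremum of $\mathbb P(\mathcal G(\ell_j,r_j))$ over all $\tau$-pairs and all outputs. Since $\ell_J>0\ge W$, we have $\pi_J=0$.

**Lemma 9.** *For $0\le j<J$ we have $\pi_j\le C\,(\pi_{j+1}+e^{-cN\tau})$.*

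*Proof.* Fix a pair and an output. For $t\in\mathcal T$, let
$$\mathcal G_t=\mathcal G(\ell_j,r_j)\cap\big\{\mathbb E_{z\sim P_t(x,\cdot)}\overline W(z,m)>\ell_j+\eta\big\}.$$
By Lemma 8 and exchangeability,
$$\mathbb P(\mathcal G(\ell_j,r_j))\le Ce^{-cN\tau}+2\sum_{t\in\mathcal T}\mathbb P(\mathcal G_t).$$
So it suffices to prove $\mathbb P(\mathcal G_t)\le n^2\pi_{j+1}+Ce^{-cN}$ for each $t$.

Put $r=r_{j+1}/5$, so that $r_j\le r$ and $\beta r^2\le\eta$. For typical $z$ with $\overline W(z,m)\ge\ell_j+\eta/2$, define
$$S(z,m)=\big\{w\in B(m,\delta/4):\ W(z,w)\ge\overline W(z,m)-\beta r^2/8\big\}.$$
Apply Lemma 7 at time $0$, where $y=z$ is deterministic. It shows that $S(z,m)$ is covered by $n$ balls of radius $r$. Hence we can greedily choose points $w_1(z,m),\dots,w_n(z,m)\in S(z,m)$, with repetitions allowed, that form a $2r$-net of $S(z,m)$. For all other $(z,m)$, put $w_i(z,m)=0$.

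Use (F5) with time $t$ to obtain instances $z,z'$. Add independent uniform indices $i,i'\in\{1,\dots,n\}$ to the two states. The result is a $\tau$-pair with instance $z$ and output $w_i(z,m)$.

By (F2) and (F4), on $\mathcal G_t$ and outside an event of probability $Ce^{-cN}$, the instances $z,z'$ are typical and
$$\rho(z,z')\le r_0,\qquad\overline W(z,m)\ge\ell_j+3\eta/4.$$
In that case
$$\rho(z,z')+\Lambda|m-m'|\le2\Lambda r_j=\beta r^2/16.$$
By (4), $\overline W(z',m')$ is within $\beta r^2/16$ of $\overline W(z,m)$. So both sets $S(z,m)$ and $S(z',m')$ are defined. All their points have potential at least
$$\ell_j+3\eta/4-3\beta r^2/16\ge\ell_{j+1},$$
for $z$ and $z'$ respectively.

Let $w_*$ maximize $W(z,\cdot)$ on $B(m,\delta/4)$. Its translate $w_*+m'-m$ lies in $B(m',\delta/4)$, and by (4),
$$W(z',w_*+m'-m)\ge\overline W(z,m)-\beta r^2/16\ge\overline W(z',m')-\beta r^2/8.$$
Thus the translate belongs to $S(z',m')$. For at least one of the $n^2$ values of $(i,i')$ we therefore have
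$$|w_i(z,m)-w_{i'}(z',m')|\le4r+r_j\le r_{j+1}.$$
For that value, the new pair satisfies $\mathcal G(\ell_{j+1},r_{j+1})$. Hence $\pi_{j+1}\ge n^{-2}(\mathbb P(\mathcal G_t)-Ce^{-cN})$. ∎

### 3.5 Conclusion

Since $J$ is a constant, Lemma 9 gives $\pi_0\le Ce^{-cN\tau}$.

If $H(x,\sigma)\ge E_*$, then $V_\emptyset(x,\sigma)=0$, so $W(x,\sigma)\ge-\beta$. If also $|\sigma-\sigma'|\le r_0$ and $\rho(x,x')\le r_0$, then (4) gives $W(x',\sigma')\ge-2\beta$, and $\mathcal G(\ell_0,r_0)$ holds. By (F4), $\mathbb P(\rho(x,x')>r_0)\le e^{-Nr_0^2/8}$. This proves Theorem 3. ∎

## 4. Proof of Theorem 4

### 4.1 A martingale bound

Let $\mathsf B$ be a Brownian motion in $\mathbb R^N$ with covariance $I/N$ per unit time. For $s\in[0,1]$, put $X_s=\mathsf B(\xi'(s))$, and let $\mathcal F_s$ be generated by $\mathsf B$ up to time $\xi'(s)$. The next lemma is the easy direction of a duality used in [AC, AMS, Mou].

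**Lemma 10.** *Let $\Sigma$ be the sphere or the cube. For every $\varepsilon>0$ there is $\kappa>0$, independent of $N$, with the following property. Let $\sigma\in\Sigma$ be $\mathcal F_1$-measurable and put $\sigma_s=\mathbb E[\sigma\mid\mathcal F_s]$. If $Q(s):=\mathbb E|\sigma_s|^2\ge s-\kappa$ for all $s$, then*
$$\mathbb E\langle X_1+\mathbf h,\sigma\rangle\le\mathsf{ALG}+\varepsilon.$$

*Proof for the sphere.* By martingale representation, $Q$ is absolutely continuous. Let $w$ be positive, continuous and nonincreasing on $[0,1]$. Cauchy–Schwarz gives
$$\mathbb E\langle X_1+\mathbf h,\sigma\rangle\le\sqrt{(h^2+\xi'(0))Q(0)}+\int_0^1\sqrt{\xi''Q'}\le\frac12\Big[(h^2+\xi'(0))w(0)+\int_0^1\xi''w\Big]+\frac12\Big[\frac{Q(0)}{w(0)}+\int_0^1\frac{Q'}w\Big].$$
Since $Q(1)=1$, the last bracket equals $1/w(1)-\int Q\,d(1/w)$. This is at most $\int_0^1 w^{-1}+\kappa/w(1)$. Up to an error $\kappa/(2w(1))$, the bound is therefore
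$$\frac12\Big[(h^2+\xi'(0))w(0)+\int_0^1\big(\xi''w+w^{-1}\big)\Big].$$
If $h^2+\xi'(1)\ge\xi''(1)$, the constant $w=(h^2+\xi'(1))^{-1/2}$ makes this equal to $\mathsf{ALG}$. Otherwise take $w(s)=\xi''(\max(s,q))^{-1/2}$ with $q>\hat q$. Then $h^2+\xi'(q)\le q\xi''(q)$, so the expression is at most $q\sqrt{\xi''(q)}+\int_q^1\sqrt{\xi''}$. This tends to $\mathsf{ALG}$ as $q\downarrow\hat q$. Choose $w$ first and then $\kappa$.

*Proof for the cube.* Fix a step function $\nu\ge0$ and a coordinate $i$. Put
$$u_s=\sqrt N(\sigma_s)_i\in[-1,1],\qquad Z_s=h+\sqrt N(X_s)_i+\int_0^s\xi''\nu u.$$
By Itô's formula, $\Phi_\nu(s,Z_s)$ has drift
$$\xi''\nu\big(u\,\partial_z\Phi_\nu-\tfrac12(\partial_z\Phi_\nu)^2\big)\le\tfrac12\xi''\nu u^2.$$
Its local martingale part is a martingale because $|\partial_z\Phi_\nu|\le1$. Using $|Z_1|\ge u_1Z_1$ and $\mathbb E u_1u_s=\mathbb Eu_s^2$, we get
$$\mathbb E\Phi_\nu(0,Z_0)\ge\mathbb E|Z_1|-\frac12\int_0^1\xi''\nu\,\mathbb Eu_s^2\ge\mathbb E\big[u_1(h+\sqrt N(X_1)_i)\big]+\frac12\int_0^1\xi''\nu\,\mathbb Eu_s^2.$$
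Average over $i$ and use $Q(s)\ge s-\kappa$. Then $\mathbb E\langle X_1+\mathbf h,\sigma\rangle$ is at most the functional in (1) plus $\frac\kappa2\int\xi''\nu$. Choose $\nu$ first and then $\kappa$. ∎

Taking $\sigma=(1,\dots,1)/\sqrt N$ in these bounds also shows that $\mathsf{ALG}\ge0$.

### 4.2 Spin glasses

The following uniform statement implies $\mathsf{BOGP}\le\mathsf{ALG}$. Step 3 of its proof uses the uniform concentration idea of [Sub2, HS2].

**Proposition 11.** *For every $\varepsilon>0$ there are $\lambda\ge1$ and $\delta>0$ with the following property. For every $d$ there is $k$ such that, for large $N$, all schedules of depth at most $d$ with steps at most $\delta$ satisfy $\operatorname{Val}_N(\mathbf s,k,\lambda)\le\mathsf{ALG}+\varepsilon$.*

*Proof.* Fix a schedule, say of depth $d$, and a root. All estimates below are uniform in both.

**Step 1: normalization.** All leaves have the same deterministic norm $R$. If $R<1/2$, the value is at most $C_0+h-\lambda/2$, which is negative for large $\lambda$.

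Otherwise divide the tree by $R$. For unit $\sigma$ we have $|m_u/R-\sigma|\le2|m_u-\sigma|$. For typical $x$, the function $H(x,\cdot)$ is $(2C_0+h)$-Lipschitz on the unit ball, so
$$H_\lambda(x,m_u)\le H(x,m_u/R)-\lambda'\operatorname{dist}(m_u/R,\Sigma),\qquad\lambda'=\lambda/2-2C_0-h>0.$$
For atypical $x$ we add $2(\operatorname{Lip}(x)-2C_0)_+$, whose mean is $o_N(1)$.

We may thus consider trees with root $m_\emptyset$ and steps $a_j\le2\delta$, for which the numbers $q_j=|m_\emptyset|^2+a_1^2+\dots+a_j^2$ satisfy $q_d=1$. It suffices to bound
$$\mathbb E\max_{(m_u)}k^{-d}\sum_{u\text{ leaf}}\big[H^\circ(x_u,m_u)+\Psi_d(m_u)\big],\qquad\Psi_d(m)=\langle\mathbf h,m\rangle-\lambda'\operatorname{dist}(m,\Sigma).\tag{9}$$

**Step 2: a linear model.** Put
$$p_j=e^{-2(t_{j+1}+\dots+t_d)},\qquad T_j=p_j\xi'(q_j),\qquad b_j=\sqrt{T_j-T_{j-1}}.$$
With $g\sim\mathcal N(0,I/N)$, define
$$\Psi_{j-1}(m)=\min_{\theta\in\mathbb R^N}\mathbb E\max_{|v|=a_j}\big[\langle b_jg+\theta,v\rangle+\Psi_j(m+v)\big].\tag{10}$$
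Each $\Psi_j$ is $\lambda$-Lipschitz. If $a_j=0$, take $\theta=0$.

Suppose $a_j>0$, so that $b_j>0$. The expectation in (10) is at least $\Psi_j(m)+a_j(|\theta|-\lambda)$. At $\theta=0$ it is at most $\Psi_j(m)+a_j(b_j+\lambda)$. So a minimizer exists and satisfies $|\theta|\le b_j+2\lambda$. The inner maximum is a convex Lipschitz function of $b_jg+\theta$. It is therefore almost surely differentiable, with gradient equal to the maximizing $v$. The first-order condition in $\theta$ gives
$$\mathbb Ev=0.\tag{11}$$

**Step 3: comparison.** We show that (9) is at most $\Psi_0(m_\emptyset)+Cd\sqrt{\log(3k)/k}$, where $C=C(\xi,\lambda)$.

For $u$ of depth $j$, put $K_u=\sqrt{p_j}\,H^\circ(x_u,\cdot)$. Fix a vertex of depth $j-1$. Write $K$ for its field and $K_1,\dots,K_k$ for the fields of its children. Abbreviate $p=p_{j-1}$, $q=q_{j-1}$ and $a=a_j$. The differences $K_i-K$ are independent of each other and of $K$, with covariance $(p_j-p)\xi/N$. For $|m|^2=q$, let
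$$\Gamma(m)=\max_{(v_i)}\frac1k\sum_i\big[K_i(m+v_i)-K(m)+\Psi_j(m+v_i)\big],$$
where the $v_i$ have length $a$ and are orthogonal to each other and to $m$. We claim that
$$\mathbb E\max_{|m|^2=q}\big[\Gamma(m)-\Psi_{j-1}(m)\big]\le C\sqrt{\log(3k)/k}.\tag{12}$$

First fix $m$. On $\{v\perp m,\ |v|=a\}$, consider the process
$$R_i(v)=K_i(m+v)-K(m)-\langle\nabla K(m),v\rangle.$$
Its covariance is $\psi(\langle v,\tilde v\rangle)/N$, where
$$\psi(r)=p_j\xi(q+r)-p\xi(q)-p\xi'(q)r.$$
The polynomial $\psi$ has nonnegative coefficients, so $|\psi'|\le\psi'(a^2)=b_j^2$ on $[-a^2,a^2]$. Hence
$$\mathbb E(R_i(v)-R_i(\tilde v))^2\le b_j^2|v-\tilde v|^2/N.$$

The Sudakov–Fernique inequality, in the form of [Vit], says that of two Gaussian processes with the same mean function, the one with larger increment variances has the larger expected maximum. With $\theta$ the minimizer in (10), it gives
$$\mathbb E\max_v\big[R_i(v)+\langle\theta,v\rangle+\Psi_j(m+v)\big]\le\Psi_{j-1}(m).$$
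The average of these brackets at $v=v_i$ differs from the average in $\Gamma(m)$ by $\langle\nabla K(m)-\theta,k^{-1}\sum_iv_i\rangle$. Since $|k^{-1}\sum_iv_i|=a/\sqrt k$, we get
$$\mathbb E\Gamma(m)\le\Psi_{j-1}(m)+C/\sqrt k.$$

Next, for admissible $(v_i)$, the variables $K_i(m+v_i)-K(m)$ are uncorrelated, and each has variance at most $\xi(1)/N$. By Gaussian concentration, $\Gamma(m)$ is subgaussian about its mean with variance proxy $\xi(1)/(kN)$. This proves (12) with the maximum restricted to a $(\sqrt q/k)$-net of the sphere of size at most $(3k)^N$.

Any other $m$ is carried to a net point by a rotation $O$ with $\|O-I\|_{\rm op}\le1/k$. Rotate the $v_i$ as well. This changes $\Gamma-\Psi_{j-1}$ by at most
$$k^{-1}\Big(\operatorname{Lip}K+k^{-1}\sum_i\operatorname{Lip}K_i+2\lambda\Big),$$
whose mean is at most $C/k$. This proves (12).

Average (12) over the vertices at each depth and telescope over the depths. At the leaves $K_u=H^\circ(x_u,\cdot)$, and at the root $\mathbb EK_\emptyset(m_\emptyset)=0$. This gives the stated bound on (9).

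**Step 4: bounding $\Psi_0$.** Realize $b_jg$ in (10) as $\mathsf B(T_j)-\mathsf B(T_{j-1})$. Start from $Y_0=m_\emptyset$, and let $Y_j-Y_{j-1}$ be the maximizing $v$ at $m=Y_{j-1}$. By (11), $(Y_j)$ is a martingale, and $\mathbb E|Y_j|^2=q_j$. Since $T_d=\xi'(1)$, unrolling (10) gives
$$\Psi_0(m_\emptyset)=\mathbb E\langle X_1+\mathbf h,Y_d\rangle-\lambda'\,\mathbb E\operatorname{dist}(Y_d,\Sigma).\tag{13}$$

Given $s$, let $j$ be least with $T_j\ge\xi'(s)$. Then $q_j\ge s$, and $Y_{\max(j-1,0)}$ is $\mathcal F_s$-measurable. Hence
$$\mathbb E\big|\mathbb E[Y_d\mid\mathcal F_s]\big|^2\ge q_{\max(j-1,0)}\ge s-4\delta^2.$$

We may assume that (13) is nonnegative. Let $\sigma$ be a nearest point to $Y_d$ in $\Sigma$. Then $e:=\mathbb E|Y_d-\sigma|\le\sqrt{h^2+\xi'(1)}/\lambda'$. Because $\mathbb E|Y_d|^2=|\sigma|^2=1$,
$$\mathbb E|Y_d-\sigma|^2=2\,\mathbb E\langle\sigma-Y_d,\sigma\rangle\le2e.$$
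So $\mathbb E|\sigma_s|^2\ge s-4\delta^2-2\sqrt{2e}$ for all $s$, and (13) is at most
$$\mathbb E\langle X_1+\mathbf h,\sigma\rangle+\sqrt{2e\,(h^2+\xi'(1))}.$$
By Lemma 10, this is at most $\mathsf{ALG}+\varepsilon/2$ once $\lambda$ is large and $\delta$ is small, independently of $d$. Finally take $k$ large, and then $N$ large. ∎

### 4.3 Random Max-CSPs

We compare with the spin glass on the cube, in the spirit of [DMS, JMSS]. Take $\lambda$ and $\delta$ from Proposition 11 for the mixture $\xi$ of $f$, with $h=0$. Let $\mathbf s$ have steps at most $\delta/2$.

**Reduction to bounded depth.** Suppose $\sum a_j^2>4$. Then every leaf is at distance at least $1$ from $\Sigma$. Hoeffding's lemma gives $\mathbb E\max_\Sigma H\le1$, so $\operatorname{Val}_N(\mathbf s,k,\lambda)\le1-\lambda\le0$.

Otherwise, group consecutive levels into blocks, closing a block as soon as its sum of $a_j^2$ reaches $\delta^2/4$. Merge each block into one level by adding its times and adding its squared steps. The new schedule $\mathbf s'$ has steps at most $\delta$ and depth at most $d=\lfloor16/\delta^2\rfloor+1$.

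In a tree for $\mathbf s$, keep all children at the first level of each block and one uniformly random child at the other levels. This gives a tree for $\mathbf s'$, with the correct law of instances and the same expected leaf average. Thus $\operatorname{Val}_N(\mathbf s,k,\lambda)\le\operatorname{Val}_N(\mathbf s',k,\lambda)$. Take $k$ from Proposition 11 for this $d$. Neither $d$ nor $k$ depends on $\mathbf s$ or $\alpha$.

**Gaussian replacement.** For a fixed root, the value for $\mathbf s'$ has the form
$$\mathbb E\max_{\vec\sigma}\Big[(NM)^{-1/2}\sum_{i\le M}Z_i(\vec\sigma)-\operatorname{pen}(\vec\sigma)\Big].$$
Here $\vec\sigma$ assigns a point of the cube to each leaf, and $\operatorname{pen}$ is a deterministic penalty. The variable $Z_i(\vec\sigma)$ is the leaf average of $f_{x_{u,i}}(\sigma_u)-\bar f$. The processes $Z_i$ are i.i.d., centered and bounded by $1$.

Two leaves whose last common ancestor has depth $j$ share their $i$th constraint with probability $p_j$. Otherwise their $i$th constraints are independent. A single constraint has covariance $\xi(\langle\sigma,\sigma'\rangle)$. So replacing each $Z_i$ by a centered Gaussian process with the same covariance gives exactly the spin glass quantity.

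Replace the maximum by $(bN)^{-1}\log\sum_{\vec\sigma}\exp(bN\,\cdot)$, at a cost of at most $k^d/b$. Now swap the processes one at a time. Each swap compares two values of $\mathbb E\log\langle e^{\theta Z}\rangle$, where $\theta=b\sqrt{N/M}$ and $\langle\cdot\rangle$ is an average over $\vec\sigma$ with weights independent of $Z$. Assume $\alpha\ge b^2$, so that $\theta\le1$.

The first two derivatives in $\theta$ at $0$ have the same expectations for the two processes. The third derivative is at most $8\langle|Z|^3e^{\theta Z}\rangle\langle e^{-\theta Z}\rangle$ in absolute value. For both processes and all $\theta\in[0,1]$, the expectation of this bound is at most an absolute constant. The total error of the swaps is therefore at most
$$CM\theta^3/(bN)\le Cb^2/\sqrt\alpha.$$

Take $b$ large and then $\alpha$ large. We obtain $\mathsf{BOGP}\le\mathsf{ALG}+2\varepsilon$. This completes the proof of Theorem 4. Together with Theorem 3, it proves Theorem 1. ∎

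## 5. Proof of Corollary 2

**(a)** By Theorem 1 and Markov's inequality, the success probability is at most
$$Ce^{-cN\tau}+c^{-2}\,\mathbb E|A(x)-A(x')|^2.$$

**(b)** The Hermite or Efron–Stein decomposition gives
$$\mathbb E|F(x)-F(x')|^2\le2B(1-e^{-D\tau})\le2BD\tau.$$
We may assume $c\le1$. Outside an event of probability $CBD\tau$, we have $|F(x)-F(x')|\le c^2/4$.

On the sphere, if also $|F(x)|\ge1$, then $|A(x)-A(x')|\le2|F(x)-F(x')|\le c$.

On the cube, condition on $F(x)$ and $F(x')$. The rounded coordinates disagree independently, with average probability at most $|F(x)-F(x')|/2\le c^2/8$. The quantity $|A(x)-A(x')|^2$ is four times the fraction of disagreements. By Hoeffding's inequality, it is at most $c^2$ outside an event of probability $e^{-c'N}$.

In both cases Theorem 1 bounds the success probability by $Ce^{-cN\tau}+CBD\tau+e^{-c'N}$. Take $\tau=\log(N/(BD))/(cN)$, which is at most $c$ for large $N$.

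**(c)** Kane [Kan] proved that a real polynomial of degree $D$ has different signs at $x$ and $x'$ with probability at most $D\arccos(e^{-\tau})/\pi$. On the cube, apply this to each coordinate of $F$. On the sphere, apply it to $\langle g,F\rangle$ for an independent Gaussian vector $g$. Given $F(x)$ and $F(x')$, the probability of a sign change is the angle between them divided by $\pi$. In both cases $\mathbb E|A(x)-A(x')|^2\le CD\sqrt\tau$. We may assume $D\ge1$. Apply (a) with $\tau=1/(D\sqrt N)$.

**(d)** The input bits are uniform. By Boppana's theorem [Bop], each output bit of a circuit of size $S$ and depth $\Delta$ has total influence $O((\log S)^{\Delta-1})$, which here is $o(N)$. A Fourier character on $j$ bits involves at most $j$ constraints. Hence $\mathbb E|A(x)-A(x')|^2$ is at most $2\tau$ times the largest total influence. Apply (a) with $N\tau\to\infty$ slowly enough. ∎
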